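# The second homotopy type of Vietoris–Rips complexes of spheres, and a counterexample to Hausmann's conjecture for round spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Adamaszek, Adams and Frick that the Vietoris–Rips complex of the round $n$-sphere is homotopy equivalent to $\mathbb S^n * (SO(n+1)/A_{n+2})$ just after its first critical scale. We find the exact scale at which this homotopy type ends, and the cells attached there. For $n=3$ and all $n\ge6$, these cells lower the connectivity. This disproves Hausmann's monotonicity conjecture for round spheres. We also determine all accumulation points of the critical diameters of $\mathbb S^2$, and deduce that its Vietoris–Rips complexes have finite homotopy type outside one explicit sequence of scales.

## 1. Introduction

Let $\mathbb S^n$ be the unit sphere with its geodesic metric. The simplices of $\mathrm{VR}(\mathbb S^n;r)$ are the finite subsets of diameter less than $r$. Put
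$$\zeta_n=\arccos\frac{-1}{n+1},\qquad \rho_n=\arccos\frac{-1}{n-2+\sqrt5},$$
$$F_n=SO(n+1)/A_{n+2},\qquad J_n=\mathbb S^n*F_n .$$
Here $F_n$ is the space of inscribed regular simplices, and $\zeta_n$ is their diameter.

### Previous results

Adamaszek and Adams [AA] determined all the homotopy types for the circle. Lim, Mémoli and Okutan [LMO] proved that $\mathrm{VR}(\mathbb S^n;r)\simeq\mathbb S^n$ for $0<r\le\zeta_n$. Work of Katz [K89, K91], together with [LMO], gives $\mathrm{VR}(\mathbb S^2;r)\simeq J_2$ for $\zeta_2<r<\rho_2$. To our knowledge, for $n\geq 3$ the homotopy type was not known at any scale in $(\zeta_n,\pi)$.

Three conjectures concern these larger scales.

1. **The second homotopy type.** Adamaszek, Adams and Frick [AAF, Theorem 5.4] showed that the closed metric thickening is homotopy equivalent to $J_n$ at the single scale $\zeta_n$. It is conjectured that $\mathrm{VR}(\mathbb S^n;r)\simeq J_n$ on some interval $(\zeta_n,\zeta_n+\varepsilon)$; see [AAF, Conjecture 5.7] and [LMO, §7]. Lim, Mémoli and Wang [LMW] recently constructed odd maps in both directions between $J_n$ and the thickening on such an interval.

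2. **Monotone connectivity.** Hausmann [H, Problem 3.12] asked whether the connectivity of the Vietoris–Rips complex of a manifold is nondecreasing in $r$. Virk [V] constructed a Riemannian counterexample. Adams, Bush and Virk conjectured that monotonicity does hold for round spheres [ABV, Conjecture 7.1].

3. **Finite type.** They also conjectured that $\mathrm{VR}(\mathbb S^n;r)$ always has the homotopy type of a finite CW complex [ABV, Conjecture 7.3].

Mémoli and Wang [MW] proved that the homotopy type is constant on intervals free of *stationary diameters*, defined in §2. They showed that these values begin at $\zeta_n$ and first accumulate at $\zeta_{n-1}$. Their results do not describe what happens at a stationary diameter.

### New results

**Theorem A.** Let $n\ge1$.

1. For $\zeta_n<r\le\rho_n$ we have $\mathrm{VR}(\mathbb S^n;r)\simeq J_n$. The inclusions between these complexes are homotopy equivalences.
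2. For $r>\rho_n$ sufficiently close to $\rho_n$, the complex is obtained from $J_n$, up to homotopy, by attaching a bundle of $(n+3)$-discs along its boundary. The base of the bundle is $O(n+1)/(\mathrm{Dih}_5\times\mathfrak S_{n-1})$, where $\mathrm{Dih}_5$ is the symmetry group of a regular pentagon.

Write $\operatorname{conn}X$ for the largest $k$ such that $X$ is $k$-connected.

**Theorem B.** Let $\zeta_n<r\le\rho_n<s$, with $s$ sufficiently close to $\rho_n$. If $n=3$ or $n\ge6$, then
$$\operatorname{conn}\mathrm{VR}(\mathbb S^n;r)=n+3,\qquad \operatorname{conn}\mathrm{VR}(\mathbb S^n;s)=n+2 .$$
For every $n\ge2$, reduced mod $2$ homology vanishes in degrees at most $n+3$ at scale $r$, and is nonzero in degree $n+3$ at scale $s$.

Thus the first conjecture is true, with sharp endpoint $\rho_n$, and the second is false. For example, we obtain
$$\mathrm{VR}(\mathbb S^3;r)\simeq \mathbb S^7\vee\mathbb S^7\vee\mathbb S^{10}\qquad\text{for }\arccos(-1/4)<r\le 3\pi/5, \tag{1.1}$$
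while $\pi_6\neq0$ immediately after $3\pi/5$.

**Theorem C.**

1. For every $n\ge1$ and every odd $q\ge3$, put $c_q=\arccos\frac{-1}{n-1+\sec(\pi/q)}$. For $s$ slightly larger than $c_q$, the inclusion $\mathrm{VR}(\mathbb S^n;c_q)\to\mathrm{VR}(\mathbb S^n;s)$ is not a homotopy equivalence.
2. The accumulation points of the stationary diameters of $\mathbb S^2$ are exactly $\pi$ and the numbers $2\pi k/(2k+1)$, $k\ge1$.
3. If $r\in(0,\pi)$ is not one of these numbers, then $\mathrm{VR}(\mathbb S^2;r)$ is homotopy equivalent to a finite CW complex.

Part 1 shows that topological transitions accumulate at $\zeta_{n-1}$, which is less than $\pi$ when $n\geq2$. Part 2 settles the two-dimensional case of [MW, Question 5.13 and Remark 5.14].

We do not decide whether homotopy connectivity is monotone for $n=2,4,5$, or whether finiteness holds at the exceptional scales of $\mathbb S^2$.

The main geometric step is a sharp inequality, independent of dimension, which classifies the stationary sets of diameter at most $\rho_n$ (§2). Sections 3 and 4 identify the cells that these sets attach. Section 5 proves Theorems A, B and C(1). Section 6 treats $\mathbb S^2$.

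## 2. The second stationary diameter

### Stationary and balanced sets

A tuple $(x_1,\dots,x_N)$ in $\mathbb S^n$ of diameter $D\in(0,\pi)$ is *stationary* if no tangent vector strictly decreases, to first order, all the distances equal to $D$. By Gordan's alternative, this holds exactly when the tuple has a *stress*. A stress is a family of symmetric weights $w_{ij}\ge0$, not all zero and supported on the diameter pairs, such that
$$\sum_j w_{ij}\bigl(x_j-(\cos D)x_i\bigr)=0\quad\text{for all }i. \tag{2.1}$$
Stationarity therefore depends only on the underlying set, and it passes to supersets of the same diameter.

We use two finiteness results [MW, Theorems B and C].

* **(F1)** For fixed $n$ and $N$, stationary $N$-tuples have only finitely many diameters.
* **(F2)** For $b<\zeta_{n-1}$, there are only finitely many stationary diameters in $(0,b]$.

Call a finite set $S$ of diameter $D\in(0,\pi)$ *balanced* if
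$$(\cos D)\,x\in\operatorname{conv}\{y\in S:\operatorname{dist}(x,y)=D\}\quad\text{for all }x\in S. \tag{2.2}$$
These are Katz's pointwise extremal sets. The endpoints of the positively weighted pairs of a stress form a set that is stationary and balanced.

A balanced set has $D>\pi/2$. To see this, take the inner product of (2.2) with a point $y$ of positive weight. The result is $\cos^2D>\cos D$.

### Lifts and frames

We use the coordinates familiar from Lovász's theta function. For $D\in(\pi/2,\pi)$, put
$$d=n+2,\qquad\theta=1-\frac1{\cos D},\qquad \delta=d-\theta .$$
The number $\delta$ increases with $D$. It equals $0$ at $\zeta_n$ and $3-\sqrt5<1$ at $\rho_n$. Define vectors in $\mathbb R^d$ by
$$u(x)=\Bigl(\sqrt{\tfrac{\theta-1}{\theta}}\,x,\ \tfrac1{\sqrt\theta}\Bigr),\qquad v=(0,\sqrt\theta).$$
This identifies $\mathbb S^n$ with $\{u:|u|=1,\ u\cdot v=1\}$. Two points are at distance at most $D$ exactly when their lifts have nonnegative inner product. They are at distance $D$ exactly when their lifts are orthogonal.

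Condition (2.2) says that $v-u$ is a nonnegative combination of the members of $S$ orthogonal to $u$. Equation (2.1) says that $\sum_jw_{ij}u_j$ is a multiple of $v-u_i$.

Let $Q$ have diameter at most $D$, with $0\in\operatorname{conv}Q$. Then $v$ lies in the cone generated by the lift of $Q$. By Carathéodory's theorem,
$$v=\sum_{i=1}^k a_iu_i,\qquad a_i>0,$$
for some linearly independent $u_i\in Q$. We call such a family a *frame*. Put $G_{ij}=u_i\cdot u_j\ge0$. Taking inner products with $u_i$ and with $v$ gives
$$b_i:=1-a_i=\sum_{j\ne i}G_{ij}a_j\ge0,\qquad \sum_i a_i=\theta. \tag{2.3}$$
Hence $\theta\le k\le d$, so $\delta\geq0$. If $\delta<1$, every frame is a basis of $\mathbb R^d$, and $\sum b_i=\delta$.

If $\delta=0$, the frame is orthonormal. The coordinates $g_i\geq0$ of any member of $Q$ then satisfy $\sum g_i=\sum g_i^2=1$, so that member belongs to the frame. This recovers Jung's theorem in the following form.

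**Lemma 2.1.** If $\operatorname{diam}Q\le\zeta_n$ and $0\in\operatorname{conv}Q$, then $Q$ is the vertex set of an inscribed regular $(n+1)$-simplex.

In the next two lemmas, assume $0<\delta<1$ and put
$$\gamma=\frac{\delta}{2-\delta},\qquad \varphi=\frac{\sqrt5-1}2 .$$
We have $\varphi+\varphi^2=1$, and $\gamma=\varphi$ exactly when $D=\rho_n$.

The first lemma is the separation estimate of [K89] and [MW, Lemma 5.2]. In these coordinates the dimension drops out of it.

**Lemma 2.2.** Let $S$ be balanced of diameter $D$, and let $u\in S$. If $u'\ne u$ is a point of the sphere within distance $D$ of every point of $S$, then $u\cdot u'\le\gamma$.

*Proof.* By (2.2), there is a frame $u,u_2,\dots,u_d$ in $S$ with every $u_j\perp u$. The vector $v'=v-u$ is interior to the cone $C\subset u^\perp$ generated by $u_2,\dots,u_d$.

A boundary point $y=\sum y_ju_j$ of $C$ has at most $d-2$ nonzero coefficients. Also $|y|^2\ge\sum y_j^2$. Therefore
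$$|v'-y|^2\ge\theta-1-\sum_j(2y_j-y_j^2)\ge\theta-1-(d-2)=1-\delta .$$
So $C$ contains the ball in $u^\perp$ of radius $\sqrt{1-\delta}$ about $v'$.

Write $u'=tu+w$ with $w\perp u$. The functional $y\mapsto w\cdot y$ is nonnegative on $C$, so
$$1-t=w\cdot v'\ge\sqrt{1-\delta}\,|w|=\sqrt{(1-\delta)(1-t^2)} .$$
Since $t<1$, this gives $t\le\gamma$. ∎

The second lemma shows that, below $\rho_n$, no point can be this far from every member of a frame while staying within distance $D$ of them all.

**Lemma 2.3.** Let $u_1,\dots,u_d$ be a frame. Suppose that $|u|=1$, $u\cdot v=1$, and $g_i:=u\cdot u_i\in[0,\gamma]$ for all $i$. Then $\gamma\ge\varphi$.

If $\gamma=\varphi$, then after renumbering, $G_{12}=G_{21}=\varphi$ and the other off-diagonal entries of $G$ vanish. Moreover, $u$ is one of the vectors
$$w_{1k}=u_1-\varphi u_2+\varphi u_k,\qquad w_{2k}=u_2-\varphi u_1+\varphi u_k\qquad(k\ge3).$$

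*Proof.* Give $\mathbb R^d$ the inner product $\langle f,h\rangle=\sum a_if_ih_i$, and put $L=I-G\operatorname{diag}(a)$. By (2.3),
$$(Lf)_i=\sum_{j}G_{ij}a_j(f_i-f_j),\qquad \langle f,Lf\rangle=\sum_{i<j}a_ia_jG_{ij}(f_i-f_j)^2 .$$
So $L$ is a weighted graph Laplacian. It is self-adjoint and positive semidefinite.

Let $s=\max_{i\ne j}(b_i+b_j)$, so that $s\le\delta$. Every eigenvalue of $L$ is at most $s$, as in the Anderson–Morley bound. Indeed, suppose $Lf=\lambda f$ with $\lambda>0$ and $f\neq0$. Then $f$ is not constant. If $f_i$ is its largest entry and $f_j$ its smallest, then
$$\lambda(f_i-f_j)=(Lf)_i-(Lf)_j\le(b_i+b_j)(f_i-f_j).$$

For $0\le\lambda\le s$ we have $(1-\lambda)^{-1}\le1+\lambda/(1-s)$. Since the frame is a basis, it follows that
$$1=|u|^2=g^{T}G^{-1}g=\langle g,(I-L)^{-1}g\rangle\le\langle g,g\rangle+\frac{\langle g,Lg\rangle}{1-s}.$$
Using $\sum a_ig_i=u\cdot v=1$ and $0\le g_i\le\gamma$, we obtain
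$$\langle g,g\rangle\le\gamma,\qquad 
\langle g,Lg\rangle\le\frac{\gamma^2}2\sum_i a_ib_i=\frac{\gamma^2}{2}\Bigl(\delta-\sum_i b_i^2\Bigr)\le\frac{\gamma^2}2\Bigl(\delta-\frac{s^2}2\Bigr). \tag{2.4}$$
The function $(\delta-s^2/2)/(1-s)$ is strictly increasing on $[0,\delta]$, because its derivative is $(\delta-s+s^2/2)/(1-s)^2$. Replacing $s$ by $\delta=2\gamma/(1+\gamma)$ gives
$$1\le\gamma+\gamma^2\,\frac{\delta(2-\delta)}{4(1-\delta)}=\gamma+\frac{\gamma^3}{1-\gamma^2}=\frac{\gamma}{1-\gamma^2}.$$
Hence $\gamma\ge\varphi$.

Suppose $\gamma=\varphi$. Then $s=\delta$, and equality holds throughout (2.4). After renumbering, $b_1=b_2=\delta/2=\varphi^2$ and all other $b_i$ vanish. Equation (2.3) now gives $a_1=a_2=\varphi$ and the stated form of $G$.

Equality in (2.4) also gives $g_i\in\{0,\varphi\}$ for all $i$, and $|g_1-g_2|=\varphi$. Since $\sum a_ig_i=1=\varphi^2+\varphi$, exactly one $g_k$ with $k\ge3$ is nonzero. These are the inner products of $w_{1k}$ or $w_{2k}$ with the frame, and they determine $u$. ∎

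**Theorem 2.4.** Up to congruence, there are exactly two stationary subsets of $\mathbb S^n$ of diameter at most $\rho_n$. One is the regular simplex. The other has $n+4$ points and diameter $\rho_n$.

*Proof.* Existence is shown in §3. Let $Q$ be stationary of diameter $D\le\rho_n$, and let $S\subset Q$ be balanced of the same diameter. Then $S$ contains a frame $u_1,\dots,u_d$. If $\delta=0$, Lemma 2.1 applies. So assume $\delta>0$.

The set $S$ is larger than the frame. Otherwise (2.2) and uniqueness of the expansion of $v$ would give $a_i=1$ for every $i$, and so $\delta=0$.

Apply Lemmas 2.2 and 2.3 to the points of $Q$ outside the frame. They show that $D=\rho_n$ and that each such point is some $w_{1k}$ or $w_{2l}$.

By (2.2), at least $d-1$ members of $S$ are orthogonal to $u_1$. Only $d-2$ of them lie in the frame, so $S$ contains some $w_{2l}$. Likewise it contains some $w_{1k}$. Direct calculation gives
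$$w_{1k}\cdot w_{2l}=\begin{cases}0,&k=l,\\-\varphi^2,&k\ne l.\end{cases}$$
All inner products in $Q$ are nonnegative. Hence $Q=\{u_1,\dots,u_d,w_{1k},w_{2k}\}$ for a single $k$. This determines its Gram matrix. ∎

## 3. Pyramids over odd polygons

Let $q\ge3$ be odd. Lift the regular $q$-gon in $\mathbb S^1$ to $\mathbb R^3$ as in §2. The associated vector $v_0$ has $|v_0|^2=1+\sec(\pi/q)$. Adjoin orthonormal *apexes* $e_1,\dots,e_{n-1}$ perpendicular to $\mathbb R^3$, and put $v=v_0+\sum e_i$.

All these $q+n-1$ unit vectors have inner product $1$ with $v$. They are therefore the lift of a set $P_q\subset\mathbb S^n$ with $\theta=n+\sec(\pi/q)$. Its diameter is $c_q$. These are the iterated pyramids of [K89, MW].

The set $P_3$ is the regular simplex. The set $P_5$ has diameter $\rho_n$. Its Gram matrix shows that its symmetry group is $\mathrm{Dih}_5\times\mathfrak S_{n-1}$.

**Lemma 3.1.**

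1. No point can be added to $P_q$ without increasing the diameter.
2. The set $P_q$ is stationary, and no proper subset of diameter $c_q$ is stationary.
3. Every tuple of diameter at most $c_q$ that is sufficiently close to an ordering of $P_q$ is congruent to that ordering.

*Proof.* (1) Each facet of the cone over the lifted polygon is orthogonal to the opposite vertex. This cone is therefore self-dual, and so is the cone generated by $P_q$. Suppose a point $u$ can be added. It lies in the dual cone and has $u\cdot v=1$, so it is a convex combination of members of $P_q$. Being a unit vector, it is one of them.

(2) Let $u',u''$ be the two polygon vertices farthest from a polygon vertex $u$. There are $\alpha,\beta>0$ with $v_0-u=\alpha(u'+u'')$ and $v_0=\beta\sum u$, where the sum runs over the polygon. Give weight $\alpha\beta$ to the diameter pairs of the polygon, weight $\beta$ to the polygon–apex pairs, and weight $1$ to the apex pairs. This is a stress, and it is positive on every diameter pair.

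A balanced subset of diameter $c_q$ contains a polygon vertex $u$, because $v$ is not in the span of the apexes. The expansion $v-u=\alpha(u'+u'')+\sum e_i$ is unique. So the subset contains $u'$, $u''$ and all the apexes. The diameter pairs of the polygon form a single cycle, so the subset is all of $P_q$.

(3) Suppose that noncongruent tuples $x^\nu$ of diameter at most $c_q$ converge to an ordering $x$ of $P_q$. Move each $x^\nu$ by an isometry so that its Euclidean distance from $x$ is minimal. The normalized differences subconverge to a tangent vector $\xi\ne0$. This vector is perpendicular to the orbit of $x$, and it lengthens no diameter pair to first order.

Since the stress is positive, $\xi$ preserves all diameter pairs to first order. In the lift, it therefore preserves the Gram matrix of the independent vectors $v,e_1,\dots,e_{n-1}$. After subtracting an infinitesimal rotation fixing $v$, it vanishes on the apexes.

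The velocities of the polygon vertices are then tangent to their circle in $\mathbb R^3$. Their angular speeds agree along the cycle of diameter pairs. So $\xi$ is an infinitesimal rotation, a contradiction. ∎

## 4. Crossing a stationary diameter

Let $C_N^{<t}$ and $C_N^{\le t}$ be the open and closed sublevel sets of diameter in $(\mathbb S^n)^N$. Deleting entries makes each family a semisimplicial space, with $N$-tuples in degree $N-1$. Write $K^{<t}$ and $K^{\le t}$ for their realizations, formed in compactly generated spaces. We use two known facts.

* A degreewise weak equivalence of semisimplicial spaces induces a weak equivalence of realizations [ERW, Theorem 2.2].
* There is a zigzag of weak equivalences between $K^{<t}$ and $\mathrm{VR}(\mathbb S^n;t)$. It is compatible up to homotopy with increasing $t$ [MW, Propositions 2.6 and 2.9].

For $0<c<\pi$, obtain $R_N^c$ from $C_N^{\le c}$ by removing the stationary tuples of diameter $c$. This family is closed under deleting entries.

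**Lemma 4.1.**

1. If $0\le a<b<\pi$ and $(a,b)$ contains no stationary diameter, then $K^{\le a}\to K^{<b}$ is a weak equivalence.
2. The inclusion $K^{<c}\to\|R^c\|$ is a weak equivalence.

*Proof.* It suffices to treat each $N$ separately. Let $T$ be a compact set of nonstationary $N$-tuples with diameters in $(0,\pi)$. A descent direction at a point of $T$ extends to a local vector field that decreases all diameter pairs at nearby tuples. Sum finitely many such fields, using nonnegative cutoff functions. The resulting flow never increases diameter, and it decreases diameter at a uniform positive rate near $T$.

(1) The function $-\cos\circ\operatorname{diam}$ is continuous and semialgebraic on a compact semialgebraic set. It can therefore be triangulated [BCR, Theorem 9.2.1]. So $C_N^{\le a}$ is a deformation retract of $C_N^{<a'}$ for some $a'\in(a,b)$.

For $a'<b'<b$, use the flow for $T=\{a'\le\operatorname{diam}\le b'\}$. It preserves $C_N^{<a'}$ and carries $C_N^{\le b'}$ into it. Every compact subset of $C_N^{<b}$ lies in some $C_N^{\le b'}$. Hence $C_N^{<a'}\to C_N^{<b}$ is a weak equivalence.

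(2) Given a compact subset of $R_N^c$, let $T$ be its part of diameter $c$. The flow preserves $C_N^{<c}$ and carries the compact set into $C_N^{<c}$ at every positive time. ∎

Now fix $P=P_q$ and $c=c_q$. Let $O=O(n+1)$, and let $\Gamma\subset O$ be the finite symmetry group of $P$. The manifold $M=O/\Gamma$ is connected, since $\Gamma$ contains a reflection.

Let $W$ be the semisimplicial set of nonempty words in the alphabet $P$. Let $\partial W$ consist of the words that omit some letter. The complex of words in any nonempty alphabet is contractible. Gluing over the proper faces of the simplex $\Delta^P$, we see that the natural $\Gamma$-equivariant map
$$\|\partial W\|\longrightarrow\partial\Delta^P \tag{4.1}$$
is a homotopy equivalence.

Let $E_N\subset C_N^{\le c}$ consist of the tuples whose underlying set is congruent to $P$. Put $B_N=C_N^{\le c}\setminus E_N$.

**Proposition 4.2.** The space $K^{\le c}$ is the homotopy pushout of
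$$\|B\|\longleftarrow O\times_\Gamma\|\partial W\|\longrightarrow M. \tag{4.2}$$
Up to homotopy, it is obtained from $\|B\|$ by attaching the disc bundle $O\times_\Gamma\Delta^P$ along its boundary. In particular, the pair $(K^{\le c},\|B\|)$ is $(|P|-2)$-connected, and
$$H_{|P|-1}(K^{\le c},\|B\|;\mathbb F_2)\cong\mathbb F_2 .$$
This group is generated by the fibre $(\|W\|,\|\partial W\|)$.

*Proof.* By Lemma 3.1(1), a tuple in $C_N^{\le c}$ belongs to $E_N$ as soon as it contains a congruent copy of $P$. Thus $B$ is closed under deleting entries. By Lemma 3.1(3), $E_N$ is open in $C_N^{\le c}$. It is also compact, so $C_N^{\le c}=B_N\sqcup E_N$ as spaces.

Evaluation $[g,w]\mapsto gw$ is a continuous bijection from $O\times_\Gamma(W\setminus\partial W)_{N-1}$ to $E_N$. Both spaces are compact Hausdorff, so it is a homeomorphism. Consequently
$$C^{\le c}=B\cup_{\,O\times_\Gamma\partial W}(O\times_\Gamma W)$$
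is a pushout in each degree.

Realization preserves pushouts and commutes with $O\times_\Gamma(-)$. The inclusion $O\times_\Gamma\|\partial W\|\to O\times_\Gamma\|W\|$ is a cofibration, because $(\|W\|,\|\partial W\|)$ is a $\Gamma$-CW pair. Its target is a bundle over $M$ with contractible fibre. This proves (4.2).

The map (4.1) identifies the right-hand arrow of (4.2), up to homotopy, with the projection of the sphere bundle $O\times_\Gamma\partial\Delta^P$. This gives the disc bundle description. The homology statement is the mod $2$ Thom isomorphism. ∎

## 5. Proofs of Theorems A, B and C(1)

By Theorem 2.4, the only stationary sets of diameter at most $\rho_n$ are the copies of $P_3$ and $P_5$. For these two sets we therefore have $B=R^c$. By Lemma 4.1(2), $K^{<c}\to\|B\|$ is then a weak equivalence.

**Proof of Theorem A.** Let $\zeta_n<r\le\rho_n$. By Theorem 2.4 and Lemma 4.1(1), the inclusion $K^{\le\zeta_n}\to K^{<r}$ is a weak equivalence. We identify $K^{\le\zeta_n}$ using Proposition 4.2 with $P=P_3$, for which $M=F_n$.

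By Lemma 2.1, no tuple in $B$ has the origin in its convex hull. So the normalized barycentre defines a map
$$\mu:\|B\|\to\mathbb S^n,\qquad [(x_0,\dots,x_k);t]\mapsto\frac{\sum t_ix_i}{|\sum t_ix_i|}.$$
The space $K^{\le0}$ is the product of $\mathbb S^n$ with the contractible complex of words in one letter. With Lemma 4.1, this shows that the inclusions
$$\mathbb S^n\to K^{\le0}\to K^{<\zeta_n}\to\|B\|$$
are weak equivalences. Their composite with $\mu$ is the identity. Hence $\mu$ is a weak equivalence.

The map $\mu$ and the projection to $F_n$ together give a map of bundles over $F_n$,
$$O\times_\Gamma\|\partial W\|\to\mathbb S^n\times F_n .$$
On each fibre it is (4.1), followed by radial projection of the boundary of a regular simplex. So it is also a weak equivalence.

Diagram (4.2) thus maps by weak equivalences to the diagram of projections
$$\mathbb S^n\longleftarrow\mathbb S^n\times F_n\longrightarrow F_n .$$
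The homotopy pushout of this diagram is $J_n$. Whitehead's theorem now proves part 1.

By (F2), there is no stationary diameter in $(\rho_n,r)$ when $r$ is close enough to $\rho_n$. Then $K^{\le\rho_n}\to K^{<r}$ is a weak equivalence. Proposition 4.2 with $P=P_5$ proves part 2. ∎

**Proof of Theorem B.** We first compute the low-degree homology of $F_n$ for $n\ge2$. The mod $2$ part of this computation also appears in [LMW, Lemma 4.2].

Write $F_n=\mathrm{Spin}(n+1)/\widetilde A$, where $\widetilde A$ is the preimage of $A_{n+2}$. The spin group is $2$-connected, so $H_i(F_n)=H_i(\widetilde A)$ for $i\le2$.

For $n=2$, the group $\widetilde A$ is binary tetrahedral, with $H_1=\mathbb Z/3$ and $H_2=0$.

Let $n\ge3$. A product of two disjoint transpositions is a half-turn in a plane, and its lifts have order four. So $\widetilde A$ is the nonsplit double cover of $A_{n+2}$, and it is perfect. By Schur's theorem, the multiplier of $A_m$ is $\mathbb Z/2$ for $m=5$ and $m\ge8$, and is $\mathbb Z/6$ for $m=6,7$. Hence
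$$H_1(F_n)=0,\qquad H_2(F_n)=\begin{cases}\mathbb Z/3,&n=4,5,\\0,&n=3\text{ or }n\ge6.\end{cases}$$
Translations act trivially on the homology of a connected group. Therefore $H_3(F_n;\mathbb Q)=H_3(SO(n+1);\mathbb Q)\ne0$.

Now $J_n=\Sigma^{n+1}F_n$ is simply connected. For every $n\ge2$, its reduced mod $2$ homology vanishes in degrees at most $n+3$. For $n=3$ and $n\ge6$, Hurewicz's theorem gives $\operatorname{conn}J_n=n+3$.

Put $X=\mathrm{VR}(\mathbb S^n;\rho_n)\simeq J_n$ and $Y=\mathrm{VR}(\mathbb S^n;s)$. Since $|P_5|=n+4$, Proposition 4.2 shows that $(Y,X)$ is $(n+2)$-connected. It also gives an exact sequence
$$H_{n+3}(Y;\mathbb F_2)\longrightarrow\mathbb F_2\longrightarrow H_{n+2}(X;\mathbb F_2)=0 .$$
Thus $H_{n+3}(Y;\mathbb F_2)\ne0$. For $n=3$ and $n\ge6$, the space $Y$ is therefore $(n+2)$-connected but not $(n+3)$-connected. ∎

**Proof of (1.1).** The space $F_3$ is a closed parallelizable $6$-manifold with $H_1=H_2=0$. It has the rational homology of $SO(4)$. By Poincaré duality, its only nonzero reduced homology groups are $H_3=\mathbb Z^2$ and $H_6=\mathbb Z$.

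A framing gives a stable map $\mathbb S^6\to F_3$ of degree one, by Pontryagin–Thom collapse. Since $J_3=\Sigma^4F_3$ is $6$-connected, Freudenthal's theorem realizes this as a map $\mathbb S^{10}\to J_3$. Together with two generators of $\pi_7(J_3)$, it gives a homology equivalence $\mathbb S^7\vee\mathbb S^7\vee\mathbb S^{10}\to J_3$. Both spaces are simply connected, so this is a homotopy equivalence. ∎

**Proof of Theorem C(1).** Take $P=P_q$ and $c=c_q$. Lemma 3.1(2) gives $\partial W\subset R^c\subset B$. So the nonzero class in Proposition 4.2 comes from $H_*(K^{\le c},\|R^c\|;\mathbb F_2)$.

By Lemma 4.1(2), $K^{<c}\to K^{\le c}$ is therefore not a weak equivalence. Since $c<\zeta_{n-1}$, (F2) and Lemma 4.1(1) show that $K^{\le c}\to K^{<s}$ is a weak equivalence for $s$ slightly larger than $c$. The claim follows. ∎

## 6. The two-sphere at large scales

**Theorem 6.1.** Let $S_\nu\subset\mathbb S^2$ be balanced sets of diameter $\pi-\varepsilon_\nu$, where $\varepsilon_\nu\to\varepsilon>0$. If $\pi/\varepsilon$ is not an odd integer, then the cardinalities $|S_\nu|$ are bounded.

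The idea is that a very large balanced set contains many nearly straight paths with the same endpoints and the same length, less than $\pi$. Equal length forces them to bend by comparable amounts. Balance bounds the bending of each path by the gap between the paths on either side of it. So only boundedly many paths can fit.

*Proof.* Suppose not, and pass to a subsequence with $|S_\nu|\to\infty$. Colour $S_\nu$ red and $-S_\nu$ blue. Points of different colours are at distance at least $\varepsilon_\nu$. Call them *adjacent* when equality holds. By (2.2) and Carathéodory's theorem, every coloured point $x$ satisfies
$$(\cos\varepsilon_\nu)\,x=\sum_y\lambda_y\,y, \tag{6.1}$$
a convex combination of at most three points adjacent to $x$.

To avoid repeated passage to subsequences, fix a nonprincipal ultrafilter on the indices $\nu$. A *vertex* is a sequence of coloured points, one for each $\nu$. All limits, equalities and inequalities below are taken along the ultrafilter. Distinct vertices with the same limit are called *twins*. Twins have the same colour.

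**Step 1: twins.** Let $x,x'$ be twins with limit $p$, and put $\tau=\lim(x'-x)/|x'-x|$. Then $\tau\perp p$. If $y$ is adjacent to $x$, then $(x'-x)\cdot y\le0$, so
$$\tau\cdot\lim y\le0. \tag{6.2}$$
Let $p_+$ and $p_-$ be the two points that are at distance $\varepsilon$ from $p$ and orthogonal to $\tau$. Take the limit of (6.1), and then the inner product with $\tau$. This shows that every $y$ of positive limiting weight tends to $p_+$ or $p_-$. Since their weighted average is $(\cos\varepsilon)p$, both limits occur. Hence:

* **(T1)** Each of $x,x'$ has adjacent vertices tending to $p_+$ and to $p_-$.

Applying (6.2) to both twins gives:

* **(T2)** If $x$ and $x'$ have adjacent vertices with a common limit, that limit is $p_+$ or $p_-$.

Suppose that $x''$ is another twin of $x$, with direction $\tau''$. Then $\tau''\cdot p_\pm\le0$ and $\tau''\cdot(p_++p_-)=0$. So $\tau''\perp p_\pm$, and the pair $\{p_+,p_-\}$ is the same for all vertices with limit $p$.

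**Step 2: many paths with common ends.** By the pigeonhole principle, there are arbitrarily large finite families of distinct vertices with a common limit. Take such a family, with limit $p$. Let $\sigma$ be the unit-speed great circle with $\sigma(0)=p$ and $\sigma(\pm\varepsilon)=p_\pm$.

A *track* is a list of successively adjacent vertices $x(t)$, indexed by an interval of integers, with $\lim x(t)=\sigma(t\varepsilon)$.

Every track with $m$ steps has $m\varepsilon<\pi$. To see this, shift the parameter so that the track starts at $0$. If $m\varepsilon\ge\pi$, choose $0\le j<m$ with $j\varepsilon\le\pi\le(j+1)\varepsilon$. Let $t$ be the even one of $j$ and $j+1$. The vertices $x(t)$ and $-x(0)$ have different colours, so $|\pi-t\varepsilon|\ge\varepsilon$. Then $\pi/\varepsilon$ equals the odd one of $j$ and $j+1$, contrary to hypothesis.

Regard our family as a family of tracks with no steps. By Step 1, two or more tracks with distinct last vertices can all be extended by one step. Among $k$ new last vertices, either at least $\sqrt k$ are distinct or at least $\sqrt k$ coincide. Keep only the corresponding tracks, and continue until the last vertices coincide. Then do the same in the backward direction.

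This process takes fewer than $\pi/\varepsilon$ steps in total. So, for any prescribed $K$, we obtain $K$ tracks
$$x_i(0),\dots,x_i(m)\qquad(1\le i\le K),\qquad 2\le m<\pi/\varepsilon .$$
They share both endpoints, and they are distinct at every interior time.

**Step 3: every track bends.** Rotate each configuration so that the two common endpoints lie on the equator. Then $\sigma$ is the equator. By (T2), the difference of two tracks at an interior time is asymptotically vertical.

Let $z_i(t)$ be the height of $x_i(t)$. Put
$$Z=\max_{i,t}|z_i(t)|>0,\qquad f_i(t)=\lim z_i(t)/Z.$$
Then $Z\to0$, $|f_i(t)|\le1$ and $f_i(0)=f_i(m)=0$.

Consider one step of a track, from height $z$ to height $z'$. Its increment $\ell$ of longitude satisfies
$$\cos\varepsilon_\nu=zz'+\sqrt{(1-z^2)(1-z'^2)}\,\cos\ell .$$
Taylor expansion gives
$$\ell=\varepsilon_\nu-\frac{(z^2+z'^2)\cos\varepsilon-2zz'}{2\sin\varepsilon}+o(Z^2).$$
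The sum of the increments is the same for every track. Define a symmetric operator on $\mathbb R^{m-1}$, with zero boundary values, by
$$(\Lambda f)(t)=2(\cos\varepsilon) f(t)-f(t-1)-f(t+1)\qquad(0<t<m).$$
Summing the expansions and dividing by $Z^2$ shows that $f_i\cdot\Lambda f_i$ does not depend on $i$.

The least eigenvalue of $\Lambda$ is $\kappa=2(\cos\varepsilon-\cos(\pi/m))>0$. Some $f_i$ has an entry of absolute value one, so the common value of $f_i\cdot\Lambda f_i$ is at least $\kappa$. Since all entries have absolute value at most one,
$$\sum_t|(\Lambda f_i)(t)|\ge\kappa\qquad\text{for every }i. \tag{6.3}$$

**Step 4: the total bending is bounded.** Let $x,x'$ be the vertices of two different tracks at an interior time $t$. Let $y,y'$ be adjacent to $x,x'$ respectively, with common limit $\sigma((t+1)\varepsilon)$ or $\sigma((t-1)\varepsilon)$. The bound on distances between colours gives
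$$(x-x')\cdot(y-y')\ge0.$$
By (T2), $x-x'$ is asymptotically vertical, and so is $y-y'$ unless it is zero. Hence, if $x$ is lower than $x'$, then $y$ is not higher than $y'$. In particular, we can number the tracks so that their heights increase with $i$ at every interior time.

Let $1<i<K$ and $0<t<m$. The vertex $x_i(t)$ has a twin above it and a twin below it. By (6.2), every vertex adjacent to it tends to one of the points $\sigma((t\pm1)\varepsilon)$. By the previous paragraph, the height of such a vertex lies between $z_{i-1}(t\pm1)$ and $z_{i+1}(t\pm1)$.

In (6.1), the total weight on each of the two sides tends to $1/2$. Taking heights and dividing by $Z$, we obtain
$$\sum_\pm f_{i-1}(t\pm1)\le2(\cos\varepsilon)f_i(t)\le\sum_\pm f_{i+1}(t\pm1).$$
The number $\sum_\pm f_i(t\pm1)$ lies between the same two bounds. Therefore
$$|(\Lambda f_i)(t)|\le\sum_\pm(f_{i+1}-f_{i-1})(t\pm1).$$
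For each $t$, the sum of the right side over $1<i<K$ telescopes and is at most $8$. Together with (6.3), this gives
$$(K-2)\kappa\le8m .$$
There are only finitely many possible values of $m$, and $\kappa$ depends only on $m$ and $\varepsilon$. Since $K$ was arbitrary, this is a contradiction. ∎

**Proof of Theorem C(2).** Every stationary diameter is realized by a set that is both stationary and balanced. Suppose that distinct stationary diameters converge to a number other than $\pi$ and the numbers $\pi-\pi/(2k+1)$. By Theorem 6.1, they are realized with a bounded number of points. This contradicts (F1).

Conversely, each $2\pi k/(2k+1)$ is an accumulation point by the stack construction [MW, Theorem D]. Their limit $\pi$ is therefore one as well. ∎

**Proof of Theorem C(3).** By part 2 and Lemma 4.1(1), there is $r'<r$ such that $\mathrm{VR}(\mathbb S^2;r')\to\mathrm{VR}(\mathbb S^2;r)$ is a homotopy equivalence.

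Send each vertex to a point of a fixed finite net, at distance less than $(r-r')/2$. This defines a simplicial map that is contiguous to the inclusion and has image in a finite subcomplex. Hence the total integral homology of $\mathrm{VR}(\mathbb S^2;r)$ is finitely generated.

The complex is simply connected, because the inclusion from a small scale is surjective on $\pi_1$ (a theorem of Virk; see [MW, Corollary 2.17]). A simply connected CW complex with finitely generated total homology is homotopy equivalent to a finite one [Ha, Proposition 4C.1]. ∎

## References

[AA] M. Adamaszek, H. Adams, *The Vietoris–Rips complexes of a circle*, Pacific J. Math. 290 (2017), 1–40.

[AAF] M. Adamaszek, H. Adams, F. Frick, *Metric reconstruction via optimal transport*, SIAM J. Appl. Algebra Geom. 2 (2018); arXiv:1706.04876.

[ABV] H. Adams, J. Bush, Ž. Virk, *The connectivity of Vietoris–Rips complexes of spheres*, arXiv:2407.15818.

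[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[ERW] J. Ebert, O. Randal-Williams, *Semisimplicial spaces*, Algebr. Geom. Topol. 19 (2019).

[Ha] A. Hatcher, *Algebraic Topology*, Cambridge University Press, 2002.

[H] J.-C. Hausmann, *On the Vietoris–Rips complexes and a cohomology theory for metric spaces*, in Prospects in Topology, Ann. of Math. Stud. 138, 1995.

[K89] M. Katz, *Diameter-extremal subsets of spheres*, Discrete Comput. Geom. 4 (1989), 117–137.

[K91] M. Katz, *On neighborhoods of the Kuratowski imbedding beyond the first extremum of the diameter functional*, Fund. Math. 137 (1991).

[LMO] S. Lim, F. Mémoli, O. B. Okutan, *Vietoris–Rips persistent homology, injective metric spaces, and the filling radius*, Algebr. Geom. Topol. 24 (2024), 1019–1100.

[LMW] S. Lim, F. Mémoli, Q. Wang, *The first plateau for the Vietoris–Rips coindex of spheres*, arXiv:2612.10355.

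[MW] F. Mémoli, Q. Wang, *Critical diameters and Vietoris–Rips filtrations*, arXiv:2609.33009.

[V] Ž. Virk, *A counter-example to Hausmann's conjecture*, Found. Comput. Math. 22 (2022).
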